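\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Ol}{O_{\mathrm{loc}}}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Im}{\operatorname{Im}}
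\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Localisation and Lifshitz tail of the Anderson hamiltonian\\ in the critical dimension $d=4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $-\Delta+\lambda\xi_\varrho$ on $\R^4$, where $\xi_\varrho$ is a mollified white noise and $\lambda$ is small. Dimension four is critical for this operator, and its natural unit of energy $\Lambda=e^{-4\pi^2/\lambda^2}$ is smaller than every power of $\lambda$. We identify a renormalised spectral edge $E_*$ and prove Anderson localisation at all energies below $E_*-\Lambda^{1-o(1)}$. We also compute the density of states on both sides of $E_*$, on a logarithmic scale. The Lifshitz tail, a stretched exponential for $d\le 3$, becomes a power law: the number of states per unit volume at a distance of order $E$ below the edge is $\Lambda^{4/3+o(1)}E^{2/3}$. The proofs rest on a non-perturbative renormalisation group.
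\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This article is devoted to the random Schr\"odinger operator
\begin{equation}\label{Eq:H}
H=-\Delta+\lambda\,\xi_\varrho\;,\qquad x\in\R^4\;,
\end{equation}
where $\xi$ is a white noise, $\xi_\varrho=\varrho*\xi$, and $\lambda>0$ is small. The function $\varrho$ is smooth, radial, non-negative, supported in the unit ball and of integral $1$. Almost surely $H$ is essentially self-adjoint and its spectrum is $\R$, see \cite{PF}. Its density of states is the locally finite measure $\nu(I)=\E\Tr(\un_{[0,1]^4}\un_I(H)\un_{[0,1]^4})$.

\medskip

In dimension $d\le3$, the weak disorder limit of \eqref{Eq:H} near the bottom of the free spectrum is the continuous Anderson hamiltonian $-\Delta+\xi$, and the unit of energy is $\lambda^{4/(4-d)}$. This operator was constructed by Fukushima and Nakao \cite{FN} for $d=1$, by Allez and Chouk \cite{AC} for $d=2$, and by Labb\'e \cite{Lab} and Gubinelli, Ugurcan and Zachhuber \cite{GUZ} for $d=3$; see \cite{HL2} for the full space. Two questions about the lower part of its spectrum are central in \cite{Lab}: how rare are the states there, and are they localised? It is shown in that paper that the eigenvalues have left tails $\exp(-cx^{2-d/2})$, and sharp constants were obtained in \cite{CvZ,HL1,Mat}. For localisation in dimension $1$ we refer to \cite{DL}.

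In dimension $4$ the unit of energy and the exponent $2-d/2$ both degenerate, and the solution theories for singular stochastic PDEs cease to apply. Two recent works consider this case on the torus, with mollification scale $\epsilon$ and coupling $\beta|\log\epsilon|^{-1/2}$. Gabriel and Rosati \cite{GR} analyse the expansion of the Green's function term by term, and find an effective variance that blows up at a critical $\beta$. Deng and Shen \cite{DS} prove Gaussian fluctuations of the Green's function when $\beta$ is small enough. These results do not describe the spectrum in infinite volume.

Localisation at low energies is known for Gaussian potentials \cite{FLM,Uek}. At weak disorder, the estimates for related models \cite{Aiz,Klo,Elg} stop at a distance from the free or renormalised edge which is a power of $\lambda$. Elgart \cite{Elg} reaches the nearly optimal distance $\lambda^{4-\epsilon}$ on $\Z^3$. In dimension $4$, the physics literature (see Suslov \cite{Sus} and the references therein) places the transition region on a scale which is exponentially small in $\lambda^{-2}$, and thus invisible at any fixed order of perturbation theory. Our first result proves localisation up to that scale. Set
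$$\Lambda:=\exp(-4\pi^2/\lambda^2)\;.$$

\begin{theorem}\label{Th:Loc}
There exists $E_*=E_*(\lambda)$, vanishing as $\lambda\downarrow0$, such that the following holds for all $\alpha\in(0,1)$, all $\epsilon>0$ and all $\lambda$ small enough. Almost surely, the spectrum of $H$ in $(-\infty,E_*-\Lambda^\alpha]$ is pure point, and every eigenfunction $\varphi$ with eigenvalue $E_*-E$ in this interval satisfies
$$\limsup_{|x|\to\infty}\frac{\log\|\varphi\|_{L^2(B(x,1))}}{|x|}\le-\Lambda^{\epsilon}\,(E\wedge1)^{1/2}\;.$$
\end{theorem}

Our second result gives the density of states, and shows that $E_*$ and $\Lambda$ are the position and the width of the edge.

\begin{theorem}\label{Th:Tail}
With the same $E_*$, for all $0<\alpha<\alpha'<1$ we have, as $\lambda\downarrow0$,
\begin{align}
\nu\big([E_*-\Lambda^{\alpha},\,E_*-\Lambda^{\alpha'}]\big)&=\Lambda^{\frac43+\frac23\alpha+o(1)}\;,\label{Eq:Below}\\
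\nu\big([E_*+\Lambda^{\alpha'},\,E_*+\Lambda^{\alpha}]\big)&=\Lambda^{2\alpha+o(1)}\;.\label{Eq:Above}
\end{align}
\end{theorem}

\begin{remark}
In terms of the distance $E=\Lambda^\alpha$ to the edge, \eqref{Eq:Above} is the Weyl law $E^2$ and \eqref{Eq:Below} is the power law $\Lambda^{4/3}E^{2/3}$, which corresponds to a density $\Lambda^{4/3}E^{-1/3}$. The exponents do not depend on $\varrho$. The two laws meet at $E=\Lambda$. There one finds one state per correlation volume $E^{-2}$, which is the heuristic criterion for the mobility edge. We prove nothing about the window $|E|\le\Lambda^{1-o(1)}$, nor about the spectral type above $E_*$.
\end{remark}

\begin{remark}
By scaling, $\epsilon^{-2}(H-E_*)$ is equivalent in law to $-\Delta+\lambda\xi_\epsilon+C_\epsilon$, where $\xi_\epsilon$ is white noise mollified at scale $\epsilon$ and $C_\epsilon=-\epsilon^{-2}E_*$. Take $\lambda=\beta|\log\epsilon|^{-1/2}$. For every $\beta<\sqrt2\,\pi$ and $E>0$, this renormalised hamiltonian is localised on $(-\infty,-E]$ once $\epsilon$ is small. For $\beta=\sqrt2\,\pi$ and $a\in(0,2)$, its number of states per unit volume in $[-\epsilon^{-a},-\epsilon^{-a/2}]$ is $\epsilon^{-2a/3+o(1)}$.
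\end{remark}

Let us explain the exponents; the heuristic is the instanton calculus of \cite{Car,Sus}. After the scales below $r$ have been eliminated, the potential looks like a white noise whose variance $v$ has increased: $v^{-1}=\lambda^{-2}-(2\pi^2)^{-1}\log r$. It blows up at $r=\Lambda^{-1/2}$. A potential creates a bound state only if its $L^2$-norm exceeds the Sobolev constant $S=(32\pi^2/3)^{1/2}$. A cube of side $r=E^{-1/2}$ therefore carries a state of size $r$ with probability $e^{-S^2/2v}=(\Lambda/E)^{4/3}$, and this gives \eqref{Eq:Below}.

The difficulty is that smaller bound states are far more numerous. At the energies of interest, each correlation volume may contain exponentially many of them. The operator is then not locally bounded below on the relevant scale, so the usual route from Lifshitz tails to localisation is closed. The small states are harmless only because few of them are resonant, and this hinges on the strict inequality $4/3>1$.

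\medskip

The proofs have three steps. We first build a deterministic map which replaces a potential by a smoother one without changing the low energy spectrum, except where the local $L^2$-norm of the potential is close to $S$. It is a variant of the Feshbach map \cite{BFS}, in the spirit of the renormalisation group methods of \cite{GK,BK,Kup,Duc}. Its nonlinear part is \emph{uniformly} small, thanks to a gain of integrability in the manner of Meyers \cite{Mey}. We then iterate this map on the noise. Gaussian integration by parts yields the flow of $v$ and, through Stein kernels \cite{NV}, sharp large deviations. Finally we bound in trace norm the effect of the discarded regions. Here we combine a Wegner estimate \cite{Weg} for the effective potentials with a resampling argument inspired by \cite{AENSS}. This comparison gives Theorem \ref{Th:Tail}, as well as the input for a multiscale analysis \cite{FS,vDK}.

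\subsection*{Organisation of the article}
Section \ref{Sec:Abstract} is deterministic and constructs the renormalisation map. Section \ref{Sec:Flow} studies its action on the noise. Section \ref{Sec:Resolv} compares the resolvents at consecutive scales. The two theorems are proved in Section \ref{Sec:Anderson}.

\subsection*{Notations}
We set $N=2\pi^2/\lambda^2$, so that $\Lambda=e^{-2N}$, and we always take $N$ large. We fix two small numbers $\delta,\eta>0$ and let
$$L=\lfloor N^\eta\rfloor\;,\qquad r_j=L^j\;,\qquad n_j=N-\log r_j\;,\qquad K=\exp\big(N/\sqrt{\log N}\big)\;.$$
The levels $j$ run from $0$ to the last integer $J$ such that $n_J\ge\delta N$. Note that $K=e^{o(N)}$ and that $K$ dominates any constant to the power $J$. The constants hidden in $\lesssim$ may depend on $\delta,\eta,\varrho$. The exponents $C$ in $L^C,N^C,K^C$ are absolute, and $\eta$ is so small that all the factors $L^C$ below are less than $N^{1/100}$. A quantity is \emph{negligible} if it is $O(e^{-DN})$ for every $D$, and an event holds \emph{w.o.p.}\ if its complement has negligible probability. We write $\|\cdot\|_p$ for the norm of $L^p(\P)$ and $A^t$ for the transpose of $A$.

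Unless stated otherwise we work on the torus $\T$ whose side is the first power of $L$ above $e^{20N}$. It is tiled by the cubes of \emph{level} $j$, of side $r_j$. For two cubes of the same level, $d(Q,Q')$ is their distance in units of their side. An operator is \emph{quasi-local} if its blocks $\un_QA\un_{Q'}$ decay like $\exp(-c\sqrt{d(Q,Q')})$ for some $c>0$.

\section{The abstract setting}\label{Sec:Abstract}

\subsection{Kernels and spaces of potentials}

Fix a radial Gevrey function $\varpi:\R^4\to[0,1]$, equal to $1$ on $B(0,1)$ and to $0$ outside $B(0,2)$, whose Fourier transform is $O(\exp(-|x|^{2/3}))$. We introduce the Fourier multipliers
$$P_j=\varpi(r_jp)\;,\qquad\Pi_j=P_j^2\;,\qquad\Gamma_j=(1-\Pi_j)\,|p|^{-2}\;.$$
In units where $r_j=1$ we have $|\nabla^k\Gamma_j(x)|\lesssim|x|^{-2-k}e^{-\sqrt{|x|}}$ for $k=0,1$. Moreover $\Gamma_j1=0$ and $P_{j+1}P_j=P_{j+1}$. For any function $f$, the operator of multiplication by $f-P_jf$ satisfies
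\begin{equation}\label{Eq:Support}
P_{j+1}\,(f-P_jf)\,P_{j+1}=0\;.
\end{equation}

A \emph{potential} is a pair $V=(h,F)$ made of a function and a kernel. It acts as the operator $h+F$. Given $a>0$, we set for any $Q\subset\T$
$$|F|(x)^2=r_j^4\int|F(x,y)|^2e^{a\sqrt{|x-y|/r_j}}dy\;,\qquad|V|_Q^2=\int_Q\big(|h(x)|^2+|F|(x)^2\big)dx\;.$$
These quantities are scale invariant. We let $\cH_j$ be the Hilbert space with norm $|\cdot|_\T$, on which $\un_Q$ acts in the variable $x$. The map $V\mapsto V1=h+F1$ is bounded from $\cH_j$ to $L^2$. The linear part of our flow is
$$\cL:\cH_j\to\cH_{j+1}\;,\qquad\cL V=\big(P_j(V1),0\big)\;.$$

\subsection{The renormalisation map}

Fix $j$ and write $P,\Pi,\Gamma$ for $P_{j+1},\Pi_{j+1},\Gamma_{j+1}$. Recall the sharp Sobolev inequality $S\|u\|_{L^4}^2\le\|\nabla u\|_{L^2}^2$, where $S^2=32\pi^2/3$, see \cite{Tal}. Given $R,\kappa>0$, let $\omega(x)=1\wedge e^{\sqrt{3R}-\sqrt{|x|}}$, and for $V=(h,F)\in\cH_j$ set
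$$\fq(x)=\int\omega\Big(\frac{x-y}{r_{j+1}}\Big)\big(|h(y)|^2+\kappa^{-2}|F|(y)^2\big)dy\;,\qquad\theta=\chi_0(\fq/S^2)\;.$$
Here $\chi_0$ is a smooth cutoff, equal to $1$ on $[0,1-3\delta]$ and to $0$ on $[1-2\delta,\infty)$. A cube $Q$ of level $j+1$ is \emph{bad} if $\sup_Q\fq\ge(1-3\delta)S^2$.

The map depends on a number $s$, $|s|\le1/L$, which will renormalise the Laplacian. Set
$$k=\frac{\cL V}{1+s}\;,\qquad W=\frac{\theta V\theta+s\Delta}{1+s}\;,\qquad W'=\theta^2k\;,$$
as well as $\psi_W=(1+\Gamma W)^{-1}$ and $t(W)=W\psi_W$. With $T=t(W)-t(W')$ and $T_0=PTP$, we define
$$\cN(s,V)=PT_0(1+\Gamma T_0)^{-1}P\;,\qquad\Phi(s,V)=\big(k,\cN(s,V)\big)\;.$$

\begin{proposition}\label{Prop:Map}
There exist $R,a,\kappa$ and $\sigma\in(0,1)$, depending only on $\delta$, such that $\Phi$ is well defined and smooth from $\cH_j$ to $\cH_{j+1}$ and, for $0\le n\le5$ and all cubes $Q$ of level $j+1$,
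\begin{equation}\label{Eq:Map}
\big|\partial_V^n\cN(s,V)[A_1,\dots,A_n]\big|_Q\lesssim L^{-\sigma}\prod_{i=1}^n\sum_{Q'}e^{-a\sqrt{d(Q,Q')}}|A_i|_{Q'}\;,
\end{equation}
uniformly in $V$. Derivatives involving $s$ obey the same bound without $L^{-\sigma}$. The Hilbert-Schmidt norm of $\un_Q\partial_V\Phi$ is $O(L^C)$. If $\theta$ is frozen, all the above operators extend analytically, with the same bounds, to complex perturbations $A$ of $V$ with $\sup_Q|A|_Q$ small.
\end{proposition}

\begin{proof}
We use units where $r_{j+1}=1$. Since $|\nabla\fq|\lesssim\fq$, the function $\theta$ is uniformly Lipschitz. If $\theta(x)\ne0$, then $\|h\|_{L^2(B(x,3R))}\le(1-\delta)S$, the norm of $F$ on that ball is at most $\kappa S$, and $|V|_Q\lesssim e^{\sqrt{\mathrm{dist}(x,Q)}/2}$ for every $Q$. Hence, for $\kappa$ small, both $f=\theta^2h/(1+s)$ and $f=W'$ satisfy $\|f\|_{L^2(B)}\le(1-\delta/2)S$ on every ball $B$ of radius $R$. There is room here for a small complex perturbation.

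\textit{Inversion.} Take a partition of unity $\sum\chi_i^2=1$ subordinate to such balls. By the Sobolev inequality,
$$\int|f||u|^2\le(1-\delta/2)\sum_i\|\nabla(\chi_iu)\|^2\le(1-\delta/2)\big(\|\nabla u\|^2+CR^{-2}\|u\|^2\big)\;.$$
On the range of $\Gamma^{1/2}$ we have $\|u\|\le\|\nabla u\|$. So for $R$ large, $\|\Gamma^{1/2}f\Gamma^{1/2}\|\le1-\delta/4$, and the blocks of $(\Gamma f)^n$ on $L^4$ are $O((1-\delta/4)^n)$. By the Hardy-Littlewood-Sobolev inequality, the blocks of $(\Gamma f)^n$ on $L^8$ are at most $C_1^ne^{-\sqrt d/2}$ for some constant $C_1$. The Riesz-Thorin theorem gives $q>4$ and $a_0>0$ such that the blocks of $\psi_f=\sum(-\Gamma f)^n$ on $L^q$ are $O(e^{-2a_0\sqrt d})$.

We fix $a$ much smaller than $a_0$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{Eq:Fy}
\int\|F(\cdot,\cdot+y)\|_{L^2(Q)}\,e^{\frac a4\sqrt{L|y|}}\,dy\lesssim|F|_Q\;.
\end{equation}
Thus $F$ is a superposition of $L^2$ functions composed with translations of size about $1/L$. In the algebra of operators on $L^q$ whose blocks are summable against $e^{a_0\sqrt d}$, the norm of $\Gamma\theta F\theta$ is $O(\kappa)$ and that of $s\Gamma\Delta=-s(1-\Pi)$ is $O(1/L)$. For $\kappa$ small, $\psi_W$ belongs to this algebra. For the same reasons $\|\Gamma^{1/2}W\Gamma^{1/2}\|\le1-\delta/8$.

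\textit{Smallness.} We have $T=\psi_{W'}^t(W-W')\psi_W$. Therefore $T_0(x,y)=\langle u,(W-W')u'\rangle$ with $u=\psi_{W'}P(\cdot-x)$ and $u'=\psi_WP(\cdot-y)$. Each of $u,u'$ is the sum of a smooth function and of $\Gamma g$, with $g\in L^{\tilde q}$ and $1/\tilde q=1/q+1/2$, and everything decays away from $x$ and $y$ respectively. Let $\sigma=1-4/q$. Young's inequality shows that the increments of $\theta u$ and $\theta u'$ over a small vector $w$ are $O(|w|^\sigma)$ in local $L^4$-norms. Now $(1+s)T_0(x,y)$ equals
$$\big\langle V1,(1-P_j)(\theta^2uu')\big\rangle+\iint F(z,z')\,\theta u(z)\big(\theta u'(z')-\theta u'(z)\big)\,dz\,dz'+s\langle u,\Delta u'\rangle\;.$$
The first term is $O(L^{-\sigma})$ because $P_j$ averages at scale $1/L$. So is the second, by \eqref{Eq:Fy}. The third is $O(1/L)$ since $\Delta u'\in L^{\tilde q}$. Hence $|T_0(x,y)|\lesssim L^{-\sigma}e^{-a_0\sqrt{|x-y|}}$. We can then invert $1+\Gamma T_0$, and \eqref{Eq:Map} follows for $n=0$.

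\textit{Derivatives.} The derivative of $\theta$ in the direction $A$ is supported in $\{\fq\le S^2\}$, and its Lipschitz norm on $Q$ is $O(\sum e^{-\sqrt{d(Q,Q')}/2}|A|_{Q'})$. A derivative of $u$ or $u'$ is again a smooth function plus $\Gamma g$ with $g\in L^{\tilde q}$. A derivative of $W-W'$ in $V$ is a combination of terms $\theta_1(A-P_j(A1))\theta_2$, where $A$ is $V$ or one of the $A_i$, and $\theta_1,\theta_2$ are Lipschitz. So the previous estimate applies to each term. The decay in \eqref{Eq:Map} comes from that of the blocks. A derivative in $s$ produces terms like $\langle u,\Delta u'\rangle=O(1)$. Analyticity is clear from the Neumann series. Finally, the outputs are smooth at scale $1/L$ and their kernels decay faster than the weight requires, which gives the Hilbert-Schmidt bound.
\end{proof}

\subsection{Intertwining relations}

Set $\tilde H=-\Delta+W$ and $\tilde H'=-\Delta+W'+\cN$. If $\theta\equiv1$, then $(1+s)\tilde H=-\Delta+V$ and $\tilde H'=-\Delta+\Phi(s,V)$. We define
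$$\Psi=\psi_W(\Pi-\Gamma\cN)\;,\quad\Xi=\psi_{W'}\Pi\;,\quad\Sigma=\psi_W\Gamma(1+\Psi^t)\;,\quad\Sigma'=\psi_{W'}\Gamma(1+\Xi^t)\;.$$
These operators are quasi-local on $L^2$. The first two have norm $O(1)$ and the last two have norm $O(r_{j+1}^2)$. Note that $\Psi u$ and $u$ have the same Fourier coefficients for $|p|\le1/r_{j+1}$.

\begin{proposition}\label{Prop:Inter}
If $V^t=V$, then $\cN^t=\cN$ and
\begin{equation}\label{Eq:Inter}
\tilde H\Psi=\Xi^t\tilde H'\;,\qquad1-\Psi\Xi=\Sigma\tilde H\;,\qquad1-\Xi\Psi=\Sigma'\tilde H'\;.
\end{equation}
If moreover $V$ is real, then $\Xi^t\tilde H'\Xi\le\tilde H$ and $\Psi^t\tilde H\Psi\le\tilde H'$.
\end{proposition}

\begin{proof}
We have $(-\Delta+W)\psi_W=-\Delta+\Pi t(W)$, and similarly for $W'$. The definition of $\cN$ gives $\Pi T(\Pi-\Gamma\cN)=\cN$. Hence
$$\tilde H\Psi=(-\Delta+\Pi t(W'))(\Pi-\Gamma\cN)+\cN=\Pi\big(-\Delta+t(W')\Pi+\psi_{W'}^t\cN\big)=\Xi^t\tilde H'\;.$$
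Next, $1+\Gamma W=\Pi+\Gamma\tilde H$ and $\Pi-\Gamma\cN=1+\Gamma W'-\Gamma\tilde H'$. Using the first identity and its transpose,
\begin{align*}
(1+\Gamma W)\Psi\Xi&=\Pi-\Gamma\Psi^t\tilde H=1+\Gamma W-\Gamma(1+\Psi^t)\tilde H\;,\\
(1+\Gamma W')\Xi\Psi&=\Pi-\Gamma\cN-\Gamma\Xi^t\tilde H'=1+\Gamma W'-\Gamma(1+\Xi^t)\tilde H'\;.
\end{align*}
This proves \eqref{Eq:Inter}. It follows that $\tilde H-\Xi^t\tilde H'\Xi=\tilde H\Sigma\tilde H$ and $\tilde H'-\Psi^t\tilde H\Psi=\tilde H'\Sigma'\tilde H'$. With $X=\Gamma^{1/2}W\Gamma^{1/2}$ we have
$$\Sigma=\Gamma^{1/2}(1+X)^{-1}\big[1+X+\Pi-\Gamma^{1/2}\cN\Gamma^{1/2}\big](1+X)^{-1}\Gamma^{1/2}\;,$$
and the bracket is positive because $\|X\|\le1-\delta/8$ and $\|\Gamma^{1/2}\cN\Gamma^{1/2}\|\lesssim L^{-\sigma}$. The case of $\Sigma'$ is the same, without the last term.
\end{proof}

We also need the Taylor expansion of $\cN$ at $(0,0)$, near which $\theta\equiv1$. Write $e=V1$. From $t(W)=W-W\Gamma W+\dots$ and \eqref{Eq:Support} we read off the following facts.
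\begin{itemize}
\item[(T1)] The linear part of $\cN$ is $\Pi(F-F1+s\Delta)\Pi$. It does not involve $h$, and it annihilates the function $1$.
\item[(T2)] For $s=0$ and $F=0$, the quadratic part is $-\Pi(h\Gamma h-k\Gamma k)\Pi$. By \eqref{Eq:Support} again, it is unchanged when a constant is added to $h$.
\item[(T3)] For $s=0$ and $V^t=V$, up to terms of order four,
$$\textstyle\int\cN1=-\langle e,\Gamma_je\rangle+\langle\Gamma e,V\Gamma e\rangle-\langle\Gamma k,k\Gamma k\rangle\;.$$
\end{itemize}
For (T3), note that $T_01$ vanishes at first order, so the factor $(1+\Gamma T_0)^{-1}$ only contributes at order four.

\section{The flow of the noise}\label{Sec:Flow}

\subsection{Definition and locality}

Given $m_0\in\R$, we define $V_j=(h_j,F_j)$ by
$$V_0=(\lambda\xi_\varrho+m_0,0)\;,\qquad V_{j+1}=\Phi(s_j,V_j)\;,\qquad s_j=-\frac18\,\E\int F_j(0,y)|y|^2dy\;,$$
as long as $|s_j|\le1/L$. These potentials are real and symmetric, and their laws are invariant under the isometries of $\T$. The number $s_j$ is the coefficient of $|p|^2$ in the symbol of $\E F_j$. It is deterministic, and it is \emph{frozen} in all the derivatives below. Let $D$ be the Malliavin derivative and set
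$$e_j=V_j1\;,\quad m_j=r_j^2\,\E e_j\;,\quad v_j=\frac{\Var\int e_j}{|\T|}\;,\quad b_j=\frac{\E\|D\int e_j\|^2}{|\T|}\;,\quad M_j=\frac{\partial V_j}{\partial m_0}\;,\quad\mu_j=\E M_j1\;.$$
With $T_t$ the Ornstein-Uhlenbeck semigroup, let $\cD=\int_0^\infty e^{-t}T_tD\,dt$. We use the following standard facts \cite{NP}: $\Cov(X,Y)=\E\langle\cD X,DY\rangle$; every $L^p(\P)$-norm of $\cD X$ is at most that of $DX$; and $\|X-\E X\|_p\lesssim\sqrt p\,\|DX\|_p$, with the Hilbert-Schmidt norm if $X$ is Hilbert valued. In particular $v_j\le b_j$.

By \eqref{Eq:Map}, one step multiplies the size of a perturbation by at most a constant. This is true for the norm of $\cH_j$ and for the norm $\sup_Qr_j^{-2}|\cdot|_Q$, with or without a weight $e^{-c\sqrt d}$. The chain rule then shows that $DV_j$ is quasi-local with prefactor $K$. It also shows that the derivatives of $V_j$ with respect to $V_0$ satisfy, for $1\le n\le3$,
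\begin{equation}\label{Eq:Lip}
r_j^{-2}\big|\partial^nV_j[f_1,\dots,f_n]\big|_Q\le K\,r_j^{2n-2}\prod_{i=1}^n\sup_x\Big(e^{-\frac a2\sqrt{\mathrm{dist}(x,Q)/r_j}}|f_i(x)|\Big)\;.
\end{equation}
For $j\ge1$ the function $h_j$ only has frequencies $O(L/r_j)$, so such bounds control operator norms up to a factor $L^C$.

A random potential or operator $Y$ of level $j$ has \emph{range} $\ell$, up to some error, if $\un_QY$ is within that error of a function of the noise at distance at most $\ell r_j$ from $Q$. For an operator we also require this function to vanish on arguments supported further away. We fix an integer $m$ so large that $L^{\sigma m/10}$ exceeds the powers of $N$ which appear in this section.

\begin{lemma}\label{Lemma:Local}
The fields $V_j,M_j,DV_j,\cD V_j$ have range $N^{10}$, up to a negligible error in $L^{2N^2}(\P)$. If their local norms are at most $N^C$ in $L^{N^2}(\P)$ at the levels up to $j$, then they also have range $(\log N)^4$, up to an error in $L^{N\log N}(\P)$ which is smaller than any power of $N$.
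\end{lemma}

\begin{proof}
The first claim follows from \eqref{Eq:Lip} and its analogue for $DV_j$, since $e^{-cN^5}$ beats every prefactor. For the second, write the fields of level $j$ as functions of those of level $(j-m)\vee0$, whose range is at most $r_j$ in absolute units. These functions consist of at most $m$ steps. By \eqref{Eq:Map}, discarding the input beyond the distance $\frac12(\log N)^4r_j$ costs $N^Ce^{-c(\log N)^2}$. The operator $T_t$ preserves ranges.
\end{proof}

Sums of fields with finite range split into boundedly many sums of independent variables, so that the Marcinkiewicz-Zygmund inequality applies. If $Y$ is a stationary potential of level $i$ and range $\ell$, and $l\ge i$, we get
\begin{equation}\label{Eq:Av1}
\big\|P_l(Y1)(x)-\E Y1\big\|_p\lesssim\sqrt p\,\ell^C\,r_l^{-2}\,\big\||Y|_Q\big\|_p\;.
\end{equation}
Let now $B$ be a stationary operator on $L^2$, of level $j-m$ and range $N^{11}$, with norm at most $N^C$ in $L^{N^2}(\P)$. Let $b=\E B1$. Then
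\begin{equation}\label{Eq:Av2}
\big\|\,\|P_{j-1}(B-b)P_{j-1}\|\,\big\|_{N^2}\le N^{-10}\;.
\end{equation}
Indeed, $\E B$ is a convolution with symbol $b+O(N^Cr_{j-m}|p|)$. The kernel of $P_{j-1}(B-\E B)P_{j-1}$ is a centred sum over the cubes of level $j-m$, so it is of size $N^Cr_{j-1}^{-4}L^{2-2m}$ with decay at scale $r_{j-1}$. We conclude with Schur's test, since a maximum over $e^{CN}$ cubes only costs a constant in $L^{N^2}(\P)$.

We write $Y=\Ol(\epsilon)$ if $Y$ is stationary, has range $(\log N)^C$ in the sense of Lemma \ref{Lemma:Local}, and $\||Y|_Q\|_p\lesssim\epsilon L^C$ for every fixed $p$. In that case $|\T|^{-1}\Var\int Y1\lesssim\epsilon^2L^C$.

\subsection{The running coupling}

\begin{proposition}\label{Prop:Flow}
There exists $m_0$ such that for all $j\le J$:
\begin{enumerate}
\item $|m_j|\le N^{-9/10}$, $|s_j|\lesssim\lambda^3L^C$, $V_j=\Ol(\lambda)$ and $F_j=\Ol(\lambda^2)$;
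\item $\|DV_j\|\lesssim\lambda$ in $L^{2N^2}(\P)$, $\|M_j-\mu_j\|\lesssim L^{-\sigma}$ in $L^{N^2}(\P)$, and $\frac12\le\mu_j\lesssim1$;
\item $v_j=(1+o(1))\,2\pi^2/n_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
We show by induction on $j$ that, if $|m_i|\le N^{-9/10}$ for all $i\le j$, then all the other bounds hold up to level $j$ and
\begin{equation}\label{Eq:Mass}
m_{j+1}=L^2m_j+O(\lambda^2L^C)\;.
\end{equation}
This suffices. Indeed, $m_j$ is continuous in $m_0$. If it maps an interval onto $[-N^{-9/10},N^{-9/10}]$, then by \eqref{Eq:Mass} so does $m_{j+1}$ on a subinterval. In the induction we only use the weak bounds $b_i\le\lambda^2L$ and $\mu_i\le L$, which we improve at the end. Let $b^*=\max_{i\le j}b_i$.

\smallskip
\textit{Derivatives.} With $i=(j-m)\vee0$, Duhamel's formula reads
\begin{equation}\label{Eq:Duhamel}
V_j=\cL^{j-i}V_i+\sum_{l=i}^{j-1}\cL^{j-1-l}\big(\Phi(s_l,\cdot)-\cL\big)(V_l)\;,
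\end{equation}
and the derivative of $\Phi-\cL$ has norm $O(L^{-\sigma})$. Hence $DV_j=P_{j-1}De_i+O(L^{-\sigma}\max_{l<j}\|DV_l\|)$. We apply \eqref{Eq:Av2} to $B=De_i(De_i)^t$, for which $b=b_i$. If $i=0$ we use $\|De_0\|\le\lambda$ instead. We get $\|DV_j\|^2\lesssim b^*$ in $L^{N^2}(\P)$. In the same way, differentiating \eqref{Eq:Duhamel} in $m_0$ and using \eqref{Eq:Av1} gives $\|M_j-\mu_j\|\lesssim L^{-\sigma}\max_{l\le j}\mu_l$. Here each term $\cL^n\partial\cN[M_l]$ is smooth at its own scale, so its operator norm is controlled by its local norms. The Hilbert-Schmidt bound of Proposition \ref{Prop:Map} now yields
\begin{equation}\label{Eq:Moments}
\big\||V_j-\E V_j|_Q\big\|_p\lesssim\sqrt p\,\lambda L^C\;,\qquad p\le2N^2\;.
\end{equation}

\textit{Sizes.} By (T1), $F_{j+1}=\Pi(F_j-F_j1+s_j\Delta)\Pi+\Ol(\lambda^2)$. By symmetry, the kernel of $\Pi(F-F1)\Pi$ at $(x,x')$ is
$$-\frac12\iint F(y,y')\big(\Pi(x-y)-\Pi(x-y')\big)\big(\Pi(x'-y)-\Pi(x'-y')\big)\,dy\,dy'\;.$$
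Each cube of level $j$ contributes $L^{-4}$ times the local norm of $F$. So the centred part of $F_j$ is contracted by $L^{-2}(\log N)^C$. In the mean, the term of order $|p|^2$ is cancelled by $s_j\Delta$, and the remainder is contracted by $L^{-1}$. This propagates $F_j=\Ol(\lambda^2)$, and gives $V_j=\Ol(\lambda)$ and \eqref{Eq:Mass}.

The linear part of $\cN$ does not contribute to $s_{j+1}$. By (T2), up to $O(\lambda^3L^C)$ the only contribution comes from a symbol which, near $p=0$, is a superposition of the functions $|p+p'|^{-2}$ with $|p'|\ge1/r_j$. These are harmonic in dimension $4$, so $s_{j+1}=O(\lambda^3L^C)$.

We record a consequence of \eqref{Eq:Duhamel} and \eqref{Eq:Av1}. For $j\ge2m$ and $\zeta=e_{j-2m}-\E e_{j-2m}$,
\begin{equation}\label{Eq:White}
e_l-\E e_l=P_{l-1}\zeta+\Ol(\lambda^2)\;,\qquad j-m\le l\le j\;.
\end{equation}
At these frequencies the covariance of $\zeta$ has symbol $v_{j-2m}+O(N^{-10})$. Also $v_{l+1}-v_l=O(\lambda^3L^C)$ for all $l$, because $\cS_l:=\int e_{l+1}-\int e_l$ is the integral of a field $\Ol(\lambda^2)$. The same bound holds for $b_{l+1}-b_l$.

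\smallskip
\textit{Linearised flow.} Let $A_i$ be a stationary symmetric potential of level $i$ and range $(\log N)^C$, and let $A_{l+1}=\partial_V\Phi(s_l,V_l)A_l$. Set $\bar A_l=\E A_l1$ and $x_l=r_l^{-2}\||A_l-\bar A_l|_Q\|_2$, and assume that $|\bar A_i|+x_i\le1$. We follow $m$ steps. By (T1), $\bar A_{l+1}-\bar A_l=O(\lambda L^C)$. By (T1) and (T2), $\partial_V\cN(s_l,V_l)[1]=r_l^2\Ol(\lambda^2)$. Duhamel's formula and \eqref{Eq:Av1} give
$$x_l\lesssim(\log N)^C\Big(L^{-2(l-i-1)_+}+\sum_{i\le l'<l}L^{-2(l-l'-2)_+}\big(L^{-\sigma}x_{l'}+\lambda^2L^C\big)\Big)\;,$$
so that $x_{i+m}\lesssim\lambda^2L^C$. Now let $j\ge2m$ and $i=j-m$. The part $A_j-\bar A_j$ contributes $O(\lambda^3L^C)$ to $\bar A_{j+1}-\bar A_j$. Since $\Gamma1=0$, the derivative of (T3) along the constant $1$ is $\|\Gamma e\|^2-\|\Gamma k\|^2$. We compute its mean with \eqref{Eq:White} and the Frullani integral
$$\int\frac{\Pi_{j-1}(p)-\Pi_j(p)}{|p|^4}\,\frac{dp}{(2\pi)^4}=\frac{\log L}{8\pi^2}=:I\;.$$
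This gives
\begin{equation}\label{Eq:Abar}
\bar A_{j+1}-\bar A_j=I\,v_j\,\bar A_j+O(\lambda^3L^C)\;.
\end{equation}

\textit{Variance.} For $j\ge2m$ we write
$$|\T|(v_{j+1}-v_j)=2\Cov\Big(\int e_{j-m},\cS_j\Big)+2\sum_{l=j-m}^{j-1}\Cov(\cS_l,\cS_j)+\Var\cS_j\;.$$
Take $A_{j-m}=DV_{j-m}[\cD\int e_{j-m}]$. This field has size $\lambda^2L^C$, its mean is $\bar A_{j-m}=v_{j-m}$, and the first covariance is exactly $|\T|(\bar A_{j+1}-\bar A_j)$. By \eqref{Eq:Abar} it equals $|\T|(Iv_j^2+O(\lambda^5L^C))$.

By (T3) and \eqref{Eq:White}, $\cS_l=-\langle\zeta,g_l\zeta\rangle+\int\Ol(\lambda^3)$ with $g_l=(\Pi_{l-1}-\Pi_l)|p|^{-2}$. The kernel of $g_l$ is $O(r_{l-1}^{-2})$, and $\zeta$ has range $N^{10}$ at level $j-2m$. So the fourth cumulant of $\zeta$ contributes at most $N^CL^{-4(m-1)}$ per unit volume, and Wick's formula applies. Since
$$g_j^2+2g_j\sum_{l=j-m}^{j-1}g_l=\big((1-\Pi_j)^2-(1-\Pi_{j-1})^2\big)|p|^{-4}\;,$$
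the remaining terms add up to $|\T|(2Iv_j^2+O(\lambda^5L^C))$. Altogether
$$v_{j+1}^{-1}=v_j^{-1}-\frac{\log L}{2\pi^2}+O(\lambda L^C)\;.$$
The first $2m$ steps change $v^{-1}$ by $O(\lambda^{-1}L^C)$. As $v_0=\lambda^2$, we obtain the third claim. In particular $v_j\lesssim1/N$.

It remains to improve the weak bounds. Applying \eqref{Eq:Abar} to $M$ gives $\frac12\le\mu_j\lesssim1$. For $b$ we use the same decomposition as for $v$. The first term is treated with $A_{j-m}=DV_{j-m}[D\int e_{j-m}]$. For the others, (T3), \eqref{Eq:White} and $\|DV_l\|^2\lesssim b^*$ give $\E\|D\cS_l\|^2\lesssim|\T|(b^*v_jI+\lambda^5L^C)$, and we use the Cauchy-Schwarz inequality. Thus $b_{j+1}-b_j\lesssim b^*N^{-1}\log L$, and $b^*\lesssim\lambda^2$.
\end{proof}

From now on $m_0$ is fixed, and we set
$$E_*=-m_0\;,\qquad H_j=-\Delta+V_j\;.$$
Thus $H_0$ is the periodic version of $H-E_*$. The following event $\Omega$ holds w.o.p.: for all $j$, we have $\frac14\le M_j\lesssim1$, and $V_j$ and $M_j$ are quasi-local with prefactors $N^Cr_j^{-2}$ and $N^C$.

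\subsection{Large deviations}

\begin{lemma}\label{Lemma:LD}
Let $\phi=(f,F)\in\cH_j$ be deterministic, with $\|f\|_{L^2}\le1$ and norm $O(1)$. Let $Y=\langle\phi,V_j-\E V_j\rangle$, and let $y>0$ be fixed. Then $\P(Y\ge y)\le e^{-y^2/2v_j+o(N)}$. If $j>m$ and $\|P_{j-1}f\|_{L^2}=1-o(1)$, this is an equality.
\end{lemma}

\begin{proof}
Let $\tau=\langle\cD Y,DY\rangle$. We use \eqref{Eq:Duhamel} for $D$ and $\cD$, and \eqref{Eq:Av2} with $B=\cD e_{j-m}(De_{j-m})^t$, for which $b=v_{j-m}$. We find that w.o.p.\ $\tau=v_j(\|P_{j-1}f\|^2+o(1))$ if $j>m$, and $\tau\le v_j(1+o(1))$ in all cases. Let $v>0$ be of order $1/N$, and let $g(x)=\exp((x_+\wedge y)^2/2v)$. The identity $\E[Yg(Y)]=\E[\tau g'(Y)]$ reads
$$e^{y^2/2v}\,\E[Y\un_{Y\ge y}]=\E[Y_-]+\E\big[(\tau/v-1)\,Yg(Y)\un_{0<Y<y}\big]\;.$$
For $v=(1+\epsilon)v_j$ the last term is non-positive up to a negligible error, which gives the upper bound. In the second case of the statement and for $v=(1-\epsilon)v_j$, it is non-negative up to a negligible error. Moreover $\E Y_-\gtrsim\lambda$, because $\E Y^2\gtrsim\lambda^2$ and $\|Y\|_4\lesssim\lambda$, and $|Y|\le N$ w.o.p. The lower bound follows.
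\end{proof}

Let $\fq_j$ be the function $\fq$ associated with $V_j$. We deduce that, for every cube $Q$ of level $j+1$,
\begin{equation}\label{Eq:pj}
\P\big(\sup\nolimits_Q\fq_j\ge(1-6\delta)S^2\big)\le p_j:=\exp\big(-\tfrac83(1-7\delta)n_j\big)\;.
\end{equation}
Indeed, $\sup_Q\fq_j^{1/2}$ is bounded by a weighted Hilbert norm of $V_j$, whose weight on $h_j$ is at most $1$. The mean of $V_j$ contributes $o(1)$. By \eqref{E q:Moments} with $p=N\log N$, the local norms of $V_j$ are at most $L^C$ w.o.p. As $V_j$ is smooth at scale $r_j/L$ and the weight decays, the weighted field is w.o.p.\ within $o(1)$ of a deterministic space of dimension $L^C$. Its norm is thus, up to $o(1)$, a maximum of $e^{L^C}=e^{o(N)}$ variables covered by Lemma \ref{Lemma:LD}. Finally $S^2/2v_j=(\frac83+o(1))n_j$.

Since $\frac83(1-7\delta)>2$, the sequence $p_jr_j^{-2}$ is increasing and bounded by $\Lambda$. This is where the sharp constants matter.

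\section{The resolvents}\label{Sec:Resolv}

In this section all quantities are restricted to $\Omega$. We let $G_j(z)=(H_j-zM_j)^{-1}$. We let $\nu_j(I)$ be the expected number, per unit volume, of eigenvalues of $M_j^{-1/2}H_jM_j^{-1/2}$ in $I$. Set
$$\Theta_j=\sup_{E\ge r_J^{-2}}E^{-2}\nu_j([-E,E])\;.$$
We fix $j<J$ and write $r=r_{j+1}$. Given a large constant $C_0$, we consider energies $E$ and spectral parameters $z$ such that
\begin{equation}\label{Eq:Range}
r_J^{-2}\le E\le K^{-C_0}r^{-2}\;,\qquad|z|\le3E\;,\qquad y:=\Im z\ge Ee^{-\delta N}\;.
\end{equation}
Note that $p_jr^{-2}\le ye^{-\delta N}$.

\begin{proposition}\label{Prop:Resolv}
Under \eqref{Eq:Range}, $G_j=(1+s_j)^{-1}\Psi G_{j+1}\Psi^t+\cE_1+\cE_2$, where
$$\|\cE_1\|\le K^C\frac{E^2}{y^2}\,\frac r{\sqrt E}\;,\qquad\frac{\E\Tr|\cE_2|}{|\T|}\le K^C\frac{E^2}{y^2}\,p_jr^{-2}\,(1+\Theta_j+\Theta_{j+1})\;.$$
The difference $G_{j+1}-(1+s_j)\Xi G_j\Xi^t$ admits a decomposition with the same bounds.
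\end{proposition}

To prove this, we add an absorbing potential near the bad cubes and show that it absorbs very little.

\subsection{Absorption near the bad cubes}

For a cube $Q$ of level $j+1$ with centre $x_Q$, we set $R=K^2r$ and
$$\chi_Q(x)=r^{-2}e^{-|x-x_Q|/R}+e^{-100N}\;,\qquad w_Q=\exp\Big(-N^2\big((1-3\delta)S^2-\sup\nolimits_Q\fq_j\big)_+\Big)\;.$$
Let $U=\sum_Qw_Q\chi_Q$. This function varies slowly at scale $N^{11}r$, it is at most $K^Cr^{-2}$, and it is at least of order $r^{-2}$ within distance $R$ of any bad cube. For $i\in\{j,j+1\}$ and $\beta\in[0,1]$ we let
$$A=H_i-zM_i-\mathrm i\beta U\;,\qquad G^\beta=A^{-1}\;.$$
Let $\sJ$ be the projection on the frequencies $|p|\le e^{N^2}$. The norm of $G^\beta(1-\sJ)$ is negligible.

\begin{lemma}\label{Lemma:Absorb}
For $\beta\ge e^{-100N}$ we have, up to a negligible error,
$$\E\|U^{1/2}G^\beta\sJ\|_\HS^2\le K^C\beta^{-1}p_jr^{-2}\,\E\|G^\beta\sJ\|^2_\HS\;.$$
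\end{lemma}

\begin{proof}
Fix $Q$. Write $\chi=\chi_Q$, $G=G^\beta$ and $G^\chi=(A-\mathrm i\chi)^{-1}$, and set
$$X=\|\chi^{1/2}G\chi^{1/2}\|\;,\qquad Y=\|\chi^{1/2}G^\chi\sJ\|_\HS^2\;.$$
Both are at most $e^{CN}$, so events of negligible probability can be ignored. Since $-\Im A\ge\beta U\ge\beta w_Q\chi$, we have $\|\chi^{1/2}G^\chi\chi^{1/2}\|\le1$ and $\beta w_QX^2\le X$. Let $\cB_n$ be the event $\sup_Q\fq_j\ge(1-n\delta)S^2$. Outside $\cB_4$, $w_Q$ is negligible. From $G=G^\chi-\mathrm iG\chi G^\chi$ we get, up to a negligible error,
\begin{equation}\label{Eq:XY}
w_Q\|\chi^{1/2}G\sJ\|_\HS^2\le2\beta^{-1}\un_{\cB_4}(1+X)Y\;.
\end{equation}

\textit{A monotone shift.} We replace $\xi$ by $\xi+t\chi/\lambda$, where $0\le t\le\tau:=K^{-C_1}$ and $C_1$ is large. The Cameron-Martin density is at most $2$ w.o.p. The function $\chi$ is almost constant at scale $N^{11}r$, and the derivative of $V_i$ along a constant is $M_i$. So \eqref{Eq:Lip} shows that $\partial_tV_i=\chi^{1/2}(M_i+o(1))\chi^{1/2}$. It also shows that $\|\chi^{-1/2}\partial_tM_i\,\chi^{-1/2}\|\le K^Cr^2$. For $C_0$ large, the operator $Z(t)=\chi^{-1/2}\partial_t(\Re A)\chi^{-1/2}$ therefore satisfies
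$$\tfrac18\le Z(t)\lesssim1\;,\qquad\|Z(t)-Z(0)\|\le K^C\tau\;.$$
Furthermore $|\partial_t\log w_{Q'}|\le K^Cr^2\chi(x_{Q'})$ for all $Q'$. Hence the positive operators $-\Im A(t)$ are all comparable within a factor $2$, and $\chi^{-1/2}(A(t)-A(0))\chi^{-1/2}$ is bounded. By the resolvent identity, $Y(t)\lesssim Y(0)$. Finally, $\cB_4$ at time $t$ implies $\cB_5$ at time $0$.

\smallskip
\textit{Wegner estimate.} We claim that $\int_0^\tau X(t)\,dt\le K^C$. Let $\epsilon\le1$. If $X(t)>1/\epsilon$, there exists $u$ such that $v=\chi^{1/2}u$ has norm $1$ and $\|\chi^{-1/2}A(t)u\|\le\epsilon$. Then $\langle u,-\Im A(t)u\rangle\le\epsilon$, so $\|u\|^2\lesssim1/y$, and $v$ is $o(1)$ outside $B(x_Q,N^2R)$. Testing the equation against $\chi u$ gives $\|\nabla v\|\le K^C/r$. Consequently $v$ lies within $1/2$ of a fixed space of dimension $n_0\le K^C$.

Consider $n$ such times $t_l$, with vectors $u_l,v_l$. We have $|\langle u_{l'},(A(t_l)-A(t_{l'})^*)u_l\rangle|\le2\epsilon$. The imaginary parts of the two operators contribute $O(\epsilon)$, by comparability and the Cauchy-Schwarz inequality. Therefore
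$$|\langle v_{l'},Z(0)v_l\rangle|\lesssim\frac\epsilon{|t_l-t_{l'}|}+K^C\tau\;,\qquad l\ne l'\;.$$
Suppose that the times are $n\epsilon$-separated and that $nK^C\tau\le1$. Then the Gram matrix of the $v_l$ has norm $O(1)$. Projecting on the fixed space, we get $n\lesssim n_0$. Taking for $n$ a large multiple of $n_0$, and then $C_1$ large, we see that $\{t:X(t)>1/\epsilon\}$ has measure $O(n_0^2\epsilon)$. The claim follows by integration.

\smallskip
\textit{Resampling.} Averaging over the shift, we obtain $\E[\un_{\cB_4}(1+X)Y]\le K^C\E[\un_{\cB_5}Y]$. By Lemma \ref{Lemma:Local} and \eqref{Eq:pj}, $\cB_5$ is contained w.o.p.\ in an event of probability at most $2p_j$ which depends only on the noise within distance $2N^{10}r$ of $Q$. We resample this part of the noise and denote the new quantities by $A',Y'$. By \eqref{Eq:Lip}, $\|\chi^{-1/2}(A-A')\chi^{-1/2}\|\le K^C$, so $Y\le K^CY'$. By independence, $\E[\un_{\cB_5}Y]\le K^Cp_j\E Y$. Finally $Y\le4\|\chi^{1/2}G\sJ\|^2_\HS$. We insert these bounds in \eqref{Eq:XY} and sum over $Q$, using $\sum_Q\chi_Q\le K^Cr^{-2}$.
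\end{proof}

\subsection{Comparison of consecutive levels}

\begin{proof}[Proof of Proposition \ref{Prop:Resolv}]
A dyadic decomposition of the spectrum gives
$$\E\|G^0\sJ\|^2_\HS\le N^C|\T|(E/y)^2(1+\Theta_i)\;.$$
We have $\partial_\beta G^\beta=\mathrm iG^\beta UG^\beta$ and $\|G^\beta U^{1/2}\|^2\lesssim(\beta y)^{-1}$. By Lemma \ref{Lemma:Absorb}, the logarithmic derivative of $1+\E\|G^\beta\sJ\|_\HS^2$ is at most $K^C\beta^{-1}e^{-\delta N/2}$ for $\beta\ge e^{-100N}$. Smaller values of $\beta$ are handled by a Neumann series, and their contribution to $G^1-G^0$ can be put in $\cE_1$. Hence
\begin{equation}\label{Eq:Absorbed}
\E\|U^{1/2}G^\beta\sJ\|_\HS^2\le K^C\beta^{-1}|\T|(E/y)^2p_jr^{-2}(1+\Theta_i)\;.
\end{equation}
Since $(G^\beta)^t=G^\beta$, integrating over $\beta$ shows that $G^1-G^0$ is of the form $\cE_1+\cE_2$, at both levels.

It remains to compare the inverses $G,G'$ of
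$$A=(1+s_j)^{-1}(H_j-zM_j-\mathrm iU)\;,\qquad A'=H_{j+1}-zM_{j+1}-\mathrm iU\;.$$
We apply Proposition \ref{Prop:Inter} to $V_j-zM_j$, with $\theta$ frozen at its value for $V_j$. Call an operator a \emph{defect} if it is the sum of $U^{1/2}BU^{1/2}$, with $\|B\|\le N^C$, and of an operator of norm $O(N^CE^2r^2)$. As $U$ varies slowly, defects are stable under multiplication by bounded quasi-local operators.

The operator $A-\tilde H$ is a defect, because $\theta=1$ outside the bad cubes. So is $A'-\tilde H'$. Indeed, by Taylor's formula, $\cN$ is affine in $z$ up to $O(N^CE^2r^2)$. Its slope differs from the kernel part of $-M_{j+1}$ only through the derivative of $\theta$, which is supported in the bad cubes. By \eqref{Eq:Inter}, $\Psi^tA-A'\Xi$ is then a defect, and
$$G=\Psi\Xi G+\Sigma+\Sigma(\tilde H-A)G\;,\qquad\Xi G=G'\Psi^t-G'(\Psi^tA-A'\Xi)G\;.$$
The term $\Psi\sJ G'U^{1/2}BU^{1/2}G\sJ$ goes into $\cE_2$, by \eqref{Eq:Absorbed}. All the other errors go into $\cE_1$, since $\|\Sigma\|\lesssim r^2$, $\|G\|\lesssim y^{-1}$ and $\|U^{1/2}G\|\lesssim y^{-1/2}$. The same is true of the error made in replacing $\Psi$ by its value at $z=0$, as the two differ by $O(N^CEr^2)$. The second statement follows in the same way from the first and third identities in \eqref{Eq:Inter}.
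\end{proof}

\begin{proposition}\label{Prop:Count}
We have $\Theta_j\le K^C$ for all $j\le J$. Let $r_J^{-2}\le E\le K^{-C_0-1}r_j^{-2}$, let $I\subset[-E,E]$ be an interval, and let $I^+$ be its $E/N$-neighbourhood. Then
$$\nu_0(I)\le\nu_j(I^+)+K^CE\,p_jr_j^{-2}\;,\qquad\nu_j(I)\le\nu_0(I^+)+K^CE\,p_jr_j^{-2}\;.$$
\end{proposition}

\begin{proof}
Consider one step, from $i$ to $i+1$. Let $I'$ be the $E/N^2$-neighbourhood of $I$, and let $\phi$ be smooth with $\un_I\le\phi\le\un_{I'}$. We insert Proposition \ref{Prop:Resolv} in the Helffer-Sj\"ostrand formula, with an almost analytic extension of order two. For $|\Im z|<Ee^{-\delta N}$ we use the trivial bound on the resolvents. This writes $\phi(M_i^{-1/2}H_iM_i^{-1/2})$ as a sum of three operators. The rank of the first is at most the number of eigenvalues of level $i+1$ in $I'$. The second has norm at most $1/2$, if $C_0$ is large. The third comes from $\cE_2$.

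Consider the vectors in the spectral subspace of $I$ which lie in the kernel of the first operator. On them, the real part of the quadratic form of the third is at least $1/2$. So their dimension is at most twice its trace norm, and
\begin{equation}\label{Eq:OneStep}
\nu_i(I)\le\nu_{i+1}(I')+K^CE\,p_ir_i^{-2}(1+\Theta_i+\Theta_{i+1})\;.
\end{equation}
The same holds with $\nu_i$ and $\nu_{i+1}$ exchanged.

For $E\ge K^{-C_0-1}r_i^{-2}$, comparison with $-\Delta$ gives $\nu_i([-E,E])\lesssim(E+N^Cr_i^{-2})^2\le K^CE^2$. In particular $\Theta_J\le K^C$. For smaller $E$ we use \eqref{Eq:OneStep} and $p_ir_i^{-2}\le Ee^{-2\delta N}$. We get $\Theta_i\le(1+1/N)\Theta_{i+1}+K^C$, whence the first claim. The second follows by summing \eqref{Eq:OneStep} over $i<j$.
\end{proof}

\section{The Anderson hamiltonian}\label{Sec:Anderson}

We set $c=\sqrt\delta$ and consider energies $E\ge\Lambda^{1-\sqrt c}$. The constants in the exponents $O(c)$ and $O(\delta)$ are absolute. We prove the two theorems for the value of $E_*$ associated with $\delta$, for $\alpha,\alpha'\in[\sqrt c,1-\sqrt c]$ with $\alpha'-\alpha\ge\sqrt c$, and with errors $O(c)$ in the exponents of $\Lambda$. The statements then follow by letting $\delta$ go to $0$ slowly enough with $\lambda$.

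\subsection{Tail estimate}

We first pass to the torus. We compare both operators with Dirichlet cubes of side $e^{10N}$. Bracketing gives one inequality, and the IMS formula with overlaps of width $e^{5N}$ gives the other. With $\epsilon=O(e^{-5N})$, we get for $|E|\le1$
$$\nu((-\infty,E_*+E-\epsilon])-\epsilon\le\nu_0((-\infty,E])\le\nu((-\infty,E_*+E+\epsilon])+\epsilon\;.$$
Since $\epsilon\ll\Lambda^2$, it suffices to prove Theorem \ref{Th:Tail} for $\nu_0$.

Given $E$, we let $E_1=E\wedge1$ and $p=(\Lambda/E_1)^{4/3}$. Note that $p$ is much smaller than $e^{-O(c)N}$. Let $j$ be the last level such that $r_j\le1\vee E_1^{-1/2}e^{-cN}$. If $j\ge1$, the error in Proposition \ref{Prop:Count} is
\begin{equation}\label{Eq:Transfer}
K^CE\,p_jr_j^{-2}\le pE^2\,e^{-\frac23cN+O(\delta)N}\;,
\end{equation}
and $pE^2=\Lambda^{4/3}E^{2/3}$ is the claimed size of the tail. It remains to count the eigenvalues of level $j$.

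Let $l>j$ be a level with $r_l=E_1^{-1/2}e^{o(N)}$. Let $\cB$ be the $N^{11}r_l$-neighbourhood of the bad cubes of $V_j,\dots,V_{l-1}$. By \eqref{Eq:pj}, $\E|\cB|\le e^{O(c)N}p|\T|$. Let $\Psi_{j,l}$ be the product of the corresponding operators $\Psi$; its norm is at most $K$. Iterating the inequalities of Proposition \ref{Prop:Inter}, and using $H_l\ge-N^Cr_l^{-2}$, we get on $\Omega$, up to negligible errors,
\begin{align}
H_j&\ge-Kr_l^{-2}-Kr_j^{-2}\un_\cB\;,\label{Eq:FormLow}\\
\Psi_{j,l}^tH_j\Psi_{j,l}&\le a_{j,l}H_l+Kr_j^{-2}\un_\cB\;,\qquad a_{j,l}=\prod_{i=j}^{l-1}(1+s_i)=1+o(1)\;.\label{Eq:FormUp}
\end{align}

\begin{proof}[Proof of Theorem \ref{Th:Tail} - upper bounds]
For \eqref{Eq:Above}, the upper bound is $\Theta_0\le K^C$. For \eqref{Eq:Below}, take $r_l$ within a factor $L$ of $KE_1^{-1/2}$. We form a convex combination of \eqref{Eq:FormLow} and of $H_j\ge-\Delta-N^Cr_j^{-2}$, with weight $\epsilon=r_j^2E_1/K$ on the latter. This gives
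$$H_j+\tfrac E3M_j\ge-\epsilon\Delta+\tfrac{E_1}{20}-Kr_j^{-2}\un_\cB\;.$$
We apply Neumann bracketing on the cubes of level $j$. Only the cubes meeting $\cB$ have non-positive eigenvalues, and each has $O(K^2\epsilon^{-2})$ of them. Therefore
\begin{equation}\label{Eq:Upper}
\nu_j((-\infty,-E/3])\le e^{O(c)N}pE_1^2\;,\qquad\nu_0([-2E,-E/2])\le e^{O(c)N}pE_1^2\;,
\end{equation}
where the second bound uses \eqref{Eq:Transfer}. We sum it over dyadic values of $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Tail} - lower bound above the edge]
Let $E=\Lambda^\alpha/2$ and take $l$ as above. The functions with frequencies $|p|\le1/r_l$ form a space of dimension of order $|\T|r_l^{-4}$, on which $\|\Psi_{j,l}u\|\ge\|u\|$ and $H_l\le N^Cr_l^{-2}$. The normalised trace of $\un_\cB$ on this space is $|\cB|/|\T|$. So with probability at least $1/2$, we have $\un_\cB\le e^{O(c)N}p$ on a subspace of half the dimension. By \eqref{Eq:FormUp} and the min-max principle, $\nu_j((-\infty,E])\ge K^{-C}E^2$.

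Let $E'=Ee^{-cN}$. We have $\nu_j([-E',E'])\le K^CE'^2$. The argument for \eqref{Eq:Upper}, with $r_l$ larger by a factor $e^{cN/2}$, gives $\nu_j((-\infty,-E'])\le e^{O(c)N}pE^2$. Hence $\nu_j([E',E])\ge K^{-C}E^2$. We conclude by applying Proposition \ref{Prop:Count} to dyadic subintervals.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Tail} - lower bound below the edge]
Let $E=\Lambda^\alpha/2$, and let $l$ be the first level such that $K^2r_l^{-2}\le E$. Fix a smooth, compactly supported function $u$ with $\|u\|_{L^4}=1$ and $\|\nabla u\|^2\le(1+\delta)S$. We dilate it to the scale $L^2r_l$, preserving these two norms, and centre it at a point $x$. Set $Y=-\langle u^2,e_l-\E e_l\rangle$. The mean of $e_l$ contributes $o(1)$ to $\langle u,H_lu\rangle$. By symmetry and \eqref{Eq:Map}, $|\langle u,(F_l-F_l1)u\rangle|\lesssim L^{-\sigma}$. Thus
$$\langle u,H_lu\rangle\le(1+\delta)S-Y+o(1)\;.$$
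Let $y=(1+2\delta)S$ and $R=r_le^{4cN}$. We call $x$ a \emph{well} if $Y\ge y$ and $\mathrm{dist}(x,\cB)\ge R$.

\smallskip
\textit{Probability of a well.} By Lemma \ref{Lemma:LD}, $\P(Y\ge y)=e^{-y^2/2v_l+o(N)}\ge pe^{-O(\delta)N}$. Let $j\le i<l$ and let $Q$ be a cube of level $i+1$. By Lemma \ref{Lemma:Local} and \eqref{Eq:pj}, the event that $Q$ is bad is contained w.o.p.\ in an event of probability at most $2p_i$ which depends only on the noise within distance $2(\log N)^4r_l$ of $Q$. The $L^2$-norm of $u^2$ near this region is $O(L^{-3})$. Hence the restriction of $DY$ to this region has norm $O(\lambda L^{-3})$ in $L^{N\log N}(\P)$. By the moment inequality, applied conditionally on the rest of the noise, resampling this region changes $Y$ by $o(1)$ w.o.p. By independence and Lemma \ref{Lemma:LD},
$$\P(Y\ge y,\ Q\mbox{ is bad})\le p_i\,e^{-y^2/2v_l+o(N)}\;.$$
There are $e^{O(c)N}$ relevant cubes, so $x$ is a well with probability at least $pe^{-O(\delta)N}$. We let $x$ range over a grid of spacing of order $N^{12}r_l$. The expected number of wells per unit volume is then at least $pE^2e^{-O(\delta)N}$.

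\smallskip
\textit{Each well gives an eigenvalue.} The functions $\Psi_{j,l}u$ attached to different wells have disjoint supports, up to negligible errors. Let $\cV_1$ be their span. By \eqref{Eq:FormUp}, its dimension is the number of wells, and $H_j\le-2E'M_j$ on $\cV_1$ for some $E'=K^{-C}E$.

The operator $T=M_j^{-1}H_j$ is self-adjoint for the scalar product defined by $M_j$. Let $\cV_2$ be its spectral subspace for $(-\infty,-E)$. On $\cV_2$ we have $\|Tv\|\le N^Cr_j^{-2}\|v\|$ and $\|\nabla v\|\le N^Cr_j^{-1}\|v\|$. Let $\phi$ be a cutoff at scale $R$, equal to $1$ within distance $R/2$ of the wells and to $0$ on $\cB$. By \eqref{Eq:FormLow}, the spectrum of $T'=M_j^{-1}(H_j+Kr_j^{-2}\un_\cB)$ lies above $-E/2$. On $\cV_2$,
$$T'\phi-\phi T=M_j^{-1}\big([H_j,\phi]+[\phi,M_j]T\big)=O\big(N^C/(r_jR)\big)\;.$$
The spectra of $T'$ and of $T|_{\cV_2}$ lie on two half-lines at distance $E/2$. Solving this Sylvester equation gives $\|\phi|_{\cV_2}\|\le N^C/(r_jRE)$. For unit vectors $v_1\in\cV_1$ and $v_2\in\cV_2$ we deduce
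$$|\langle v_2,(H_j+E'M_j)v_1\rangle|=|\langle(T+E')v_2,M_jv_1\rangle|\le\frac{N^C}{r_j^3RE}\ll E'\;.$$
So $H_j+E'M_j$ is negative definite on $\cV_1\oplus\cV_2$. The number of eigenvalues of $T$ in $[-E,-E']$ is therefore at least $\dim\cV_1$, and $\nu_j([-E,-E'])\ge pE^2e^{-O(\delta)N}$. Since $\delta\ll c$, this is much larger than \eqref{Eq:Transfer}. We conclude by applying Proposition \ref{Prop:Count} to dyadic subintervals.
\end{proof}

\subsection{Multiscale analysis}

The gain provided by Proposition \ref{Prop:Resolv} is too small to pay for a cutoff at scale $1$ in a geometric resolvent identity. We thus work with solutions rather than with Green's functions. Let $\sC(R)=(-R,R)^4$. Let $q_z(R',R)$ be the best constant in
$$\|u\|_{L^2(\sC(R'))}\le q\,\|u\|_{L^2(\sC(R))}\qquad\mbox{for all solutions of }(H-E_*-z)u=0\mbox{ in }\sC(R)\;.$$
It depends only on the noise in $\sC(R+1)$. It has the same law on $\R^4$ and on $\T$, as long as that cube fits in $\T$. We always take $\Re z\le0$, $0\le\Im z\le1$ and $10\le\ell\le e^{2N}$. We say that $z$ is \emph{$\ell$-regular} if
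$$\P\big(q_z(\ell,10\ell)>1/N\big)\le e^{-\sqrt N}\;.$$

\begin{lemma}\label{Lemma:MSA}
Let $z$ be $\ell$-regular. Set $N_k=N+k$, $R_0=N^2\ell$, $R_{k+1}=N_k^4R_k$ and $a_k=R_k/N_k^2$. Then for all $k\ge1$,
$$\P\big(q_z(a_k,R_k)>e^{-R_k/2\ell}\big)\le\exp(-N_k^{5/4})\;.$$
\end{lemma}

\begin{proof}
We show that $\P(q_z(a_k,R_k)>e^{-\gamma_kR_k})\le\pi_k$ for suitable $\gamma_k\ge1/2\ell$. Here $\pi_0=e^{-\sqrt N/2}$, and $\pi_k=\exp(-N_k^{5/4})$ for $k\ge1$. With probability at least $1-\pi_0$, all the translates of $q_z(\ell,10\ell)$ by points of $\ell\Z^4\cap\sC(R_0)$ are at most $1/N$. We then gain a factor $O(1/N)$ over each distance $11\ell$, which gives the case $k=0$ with $\gamma_0=1/\ell$.

For the induction step, call a point of $a_k\Z^4\cap\sC(R_{k+1})$ singular if the bound of rank $k$ fails there. By independence, the probability of finding $N_k^2$ singular points at mutual distances larger than $3R_k$ is at most $(N_k^{25}\pi_k)^{N_k^2}\le\pi_{k+1}/2$.

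Consider the radii $\rho_i=a_{k+1}+i(R_k+3a_k)\le R_{k+1}$. The mean of $\xi$ on $\sC(\rho_i+2)$ is a Gaussian variable which shifts the potential on $\sC(\rho_i+1)$ by a constant. Hence the Dirichlet spectrum of the latter cube comes within $\epsilon$ of $z$ with probability $O(\epsilon\lambda^{-1}R_{k+1}^C)$. Note that $\log R_{k+1}\ll N_k^{5/4}$. We apply the Dirichlet resolvent to a cutoff of $u$, and use Caccioppoli's inequality and a Gaussian bound on $\sup|\xi_\varrho|$. Outside an event of probability $\pi_{k+1}/2$, this gives for all $i$ and all solutions $u$
$$\|u\|_{L^2(\sC(\rho_i))}\le\exp(N_k^{3/2})\,\|u\|_{L^2(\sC(\rho_i+2)\setminus\sC(\rho_i-1))}\;.$$
For all but $O(N_k^2)$ indices $i$, this shell is covered by translates of $\sC(a_k)$ centred at non-singular points. The right-hand side is then at most $\exp(2N_k^{3/2}-\gamma_kR_k)\|u\|_{L^2(\sC(\rho_{i+1}))}$. For the other indices we use the inclusion $\sC(\rho_i)\subset\sC(\rho_{i+1})$. So we can take
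$$\gamma_{k+1}=\gamma_k\big(1-O(N_k^{-2})\big)\Big(1-\frac{2N_k^{3/2}}{\gamma_kR_k}\Big)\;,$$
and the product of all these factors is $1-o(1)$.
\end{proof}

The function $G_0(z)f$ is a solution away from the support of $f$. The case $k=1$ and a union bound thus have the following consequence. If $z$ is $\ell$-regular and $\Im z\ge\Lambda$, then w.o.p.
\begin{equation}\label{Eq:Finite}
\|\un_AG_0(z)\un_B\|\mbox{ is negligible, uniformly over all $A,B\subset\T$ with }\mathrm{dist}(A,B)\ge N^7\ell\;.
\end{equation}

\begin{proposition}\label{Prop:Regular}
For every $E\ge\Lambda^{1-\sqrt c}$, the point $z=-E$ is $\ell$-regular with $\ell=N^8e^{cN}E_1^{-1/2}$.
\end{proposition}

\begin{proof}
We first show that $z=-E+\mathrm iy$ is $\ell_y$-regular, with $\ell_y=y^{-1/2}e^{cN}$, for all $y\in[E_1/N^2,1]$. We use the following notation. Given a solution $u$ in $\sC(10\ell)$ of norm $1$, we multiply it by a smooth cutoff equal to $1$ on $\sC(9\ell)$. This gives a function $v$ on $\T$. The function $f=(H_0-z)v$ vanishes on $\sC(9\ell)$, and $\|f\|\le N^C$ on $\Omega$.

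We also use the Combes-Thomas argument at level $i$. Let $\phi$ be a smooth weight, bounded by $N^2$, with slope $\gamma\le N^{-20}/r_i$. Conjugating by $e^\phi$ changes $H_i-zM_i$ by an operator whose product with $G_i$ has norm at most $N^C\gamma/(r_iy)$. So $G_i(z)$ is negligible beyond the distance $N^C/(r_iy)$. This holds for $i=0$, and for $i>0$ when $|z|\le r_i^{-2}$. Applied to $v=G_0(z)f$, it settles the case $y\ge e^{-cN}$.

\smallskip
\textit{Decreasing the imaginary part.} Let $y<e^{-cN}$, and assume the claim for $y'=ye^{cN/10}$ and $z'=-E+\mathrm iy'$. Let $\ell=\ell_y$, and let $i$ be the last level with $r_i\le y^{-1/2}e^{-cN/2}$. We iterate Proposition \ref{Prop:Resolv}, with $N^2y$ in the role of $E$, and obtain
$$G_0(z)=a_{0,i}^{-1}\Psi_{0,i}G_i(z)\Psi_{0,i}^t+\cE_1+\cE_2\;,\quad\|\cE_1\|\le\frac{K^Ce^{-cN/2}}y\;,\quad\frac{\E\Tr|\cE_2|}{|\T|}\le K^Cp_ir_i^{-2}\;.$$
The first term is negligible beyond the distance $\ell$. By difference, $\|\cE_2\|\le K^C/y$. So, on average over the position of the cube,
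$$\E\|\un_{\sC(\ell)}\cE_2\|^2_\HS\lesssim\ell^4\,\frac{K^C}y\,p_ir_i^{-2}\le e^{O(c)N}p\,y^{-2}\;.$$
By stationarity of $G_0$ and Markov's inequality, with probability at least $1-e^{-cN}$,
\begin{equation}\label{Eq:Decay}
\|\un_{\sC(\ell)}G_0(z)\un_{\sC(4\ell)^c}\|\le K^Ce^{-cN/2}/y\;.
\end{equation}
Write $G'=G_0(z')$, $\zeta=z-z'$ and $\un=\un_{\sC(5\ell)}$. From $v=G'f+\zeta G'v$ and $(1-\zeta G')^{-1}=1+\zeta G_0(z)$ we get
$$\un v=\big(1+\zeta G_0(z)\big)\big(\un G'f+\zeta[\un,G']v\big)\;.$$
By \eqref{Eq:Finite} for $z'$, the term $\un G'f$ is negligible, and $[\un,G']v$ is negligible on $\sC(4\ell)$. Also $\|\zeta[\un,G']\|\le2$. Hence \eqref{Eq:Decay} gives $\|u\|_{L^2(\sC(\ell))}\le K^Ce^{-cN/2}y'/y\le1/N$. The claim follows in $O(1/c)$ steps.

\smallskip
\textit{Reaching the real axis.} Let now $z=-E$, $y=E_1/N^2$ and $\ell=N^7\ell_y$. With $G'=G_0(z+\mathrm iy)$ we have $v=G'f-\mathrm iyG'v$. The first term is negligible on $\sC(\ell)$, by \eqref{Eq:Finite}. With $I=[-2E,-E/2]$, the spectral theorem gives
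$$y\|\un_{\sC(\ell)}G'\|\le2N^{-2}+\|\un_{\sC(\ell)}\un_I(H_0)\|\;.$$
By \eqref{Eq:Upper}, the square of the last norm has expectation at most $(2\ell)^4\nu_0(I)\le e^{O(c)N}p$. Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Loc}]
We work on $\R^4$. Let $E$ and $\ell$ be as in Proposition \ref{Prop:Regular}. Call the energy $E_*-E$ \emph{good} if, for all large $k$, the bound $q_{-E}(a_k,R_k)\le e^{-R_k/2\ell}$ holds around every $x\in a_k\Z^4$ with $R_{k+1}/4\le|x|\le4R_{k+2}$. The number of these points is polynomial in $N_k$. By Lemma \ref{Lemma:MSA} and the Borel-Cantelli Lemma, each given energy is almost surely good. By Fubini's Theorem, the set $\mathcal Z$ of energies in our range which are not good almost surely has zero Lebesgue measure.

At a good energy, let $u$ be a polynomially bounded solution and let $R_{k+1}\le|x|\le R_{k+2}$. We iterate the bound of rank $k$ from $x$, over a distance of order $|x|$. This shows that $u$ decays exponentially, at a rate at least of order $1/\ell$.

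The set $\mathcal Z$ does not change when the noise is modified on a bounded set. Fix $R$ and condition on the component of $\xi$ orthogonal to $\un_{\sC(R+1)}$. Then $H=H'+tW$, where $t$ is Gaussian and $W=\varrho*\un_{\sC(R+1)}\ge0$ equals $1$ on $\sC(R)$. The spectral averaging bound \cite{CH} states that
$$\int\big\langle f,W^{1/2}\un_A(H'+tW)W^{1/2}f\big\rangle\,\frac{dt}{1+t^2}\lesssim|A|\,\|f\|^2$$
for every Borel set $A$. Hence $\un_{\mathcal Z}(H)\un_{\sC(R)}=0$ almost surely, and letting $R\to\infty$ gives $\un_{\mathcal Z}(H)=0$.

Since $\nu$ is locally finite, the operator $(1+|x|)^{-3}\un_I(H)$ is almost surely Hilbert-Schmidt for every bounded $I$. The eigenfunction expansion theorem \cite{PSW} then provides, for spectrally almost every energy, a non-zero solution $u$ with $(1+|x|)^{-3}u\in L^2$. In our range, spectrally almost every energy is good, so that $u$ is an eigenfunction. There are at most countably many eigenvalues, so the spectrum in this range is pure point. Finally, every eigenvalue lies outside $\mathcal Z$, and the decay rate $1/\ell=\Lambda^{O(c)}E_1^{1/2}$ is the one claimed.
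\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Aiz} M.~Aizenman. Localization at weak disorder: some elementary bounds. \emph{Rev. Math. Phys.} 6 (1994).
\bibitem{AENSS} M.~Aizenman, A.~Elgart, S.~Naboko, J.~Schenker and G.~Stolz. Moment analysis for localization in random Schr\"odinger operators. \emph{Invent. Math.} 163 (2006).
\bibitem{AC} R.~Allez and K.~Chouk. The continuous Anderson hamiltonian in dimension two. arXiv:1511.02718.
\bibitem{BFS} V.~Bach, J.~Fr\"ohlich and I.~M.~Sigal. Renormalization group analysis of spectral problems in quantum field theory. \emph{Adv. Math.} 137 (1998).
\bibitem{BK} J.~Bricmont and A.~Kupiainen. Random walks in asymmetric random environments. \emph{Comm. Math. Phys.} 142 (1991).
\bibitem{Car} J.~L.~Cardy. Electron localisation in disordered systems and classical solutions in Ginzburg-Landau field theory. \emph{J. Phys. C} 11 (1978).
\bibitem{CvZ} K.~Chouk and W.~van Zuijlen. Asymptotics of the eigenvalues of the Anderson Hamiltonian with white noise potential in two dimensions. \emph{Ann. Probab.} 49 (2021).
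\bibitem{CH} J.-M.~Combes and P.~D.~Hislop. Localization for some continuous, random Hamiltonians in $d$-dimensions. \emph{J. Funct. Anal.} 124 (1994).
\bibitem{DS} Y.~Deng and H.~Shen. The four-dimensional Anderson model: a case study for critical SPDEs. arXiv:2607.10105.
\bibitem{vDK} H.~von Dreifus and A.~Klein. A new proof of localization in the Anderson tight binding model. \emph{Comm. Math. Phys.} 124 (1989).
\bibitem{Duc} P.~Duch. Lecture notes on the flow equation approach to singular stochastic PDEs. arXiv:2511.07120.
\bibitem{DL} L.~Dumaz and C.~Labb\'e. Anderson localization for the 1-d Schr\"odinger operator with white noise potential. \emph{J. Funct. Anal.} 286 (2024).
\bibitem{Elg} A.~Elgart. Lifshitz tails and localization in the three-dimensional Anderson model. \emph{Duke Math. J.} 146 (2009).
\bibitem{FLM} W.~Fischer, H.~Leschke and P.~M\"uller. Spectral localization by Gaussian random potentials in multi-dimensional continuous space. \emph{J. Stat. Phys.} 101 (2000).
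\bibitem{FS} J.~Fr\"ohlich and T.~Spencer. Absence of diffusion in the Anderson tight binding model for large disorder or low energy. \emph{Comm. Math. Phys.} 88 (1983).
\bibitem{FN} M.~Fukushima and S.~Nakao. On spectra of the Schr\"odinger operator with a white Gaussian noise potential. \emph{Z. Wahrsch. Verw. Gebiete} 37 (1977).
\bibitem{GR} S.~Gabriel and T.~Rosati. Fluctuations in the weakly coupled 4D Anderson Hamiltonian. arXiv:2602.22509.
\bibitem{GK} K.~Gaw\k{e}dzki and A.~Kupiainen. Non-trivial continuum limit of a $\phi^4_4$ model with negative coupling constant. \emph{Nucl. Phys. B} 257 (1985).
\bibitem{GUZ} M.~Gubinelli, B.~Ugurcan and I.~Zachhuber. Semilinear evolution equations for the Anderson Hamiltonian in two and three dimensions. \emph{Stoch. PDE: Anal. Comp.} 8 (2020).
\bibitem{HL1} Y.-S.~Hsu and C.~Labb\'e. Asymptotic of the smallest eigenvalues of the continuous Anderson Hamiltonian in $d\le3$. \emph{Stoch. PDE: Anal. Comp.} 11 (2023).
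\bibitem{HL2} Y.-S.~Hsu and C.~Labb\'e. Construction and spectrum of the Anderson Hamiltonian with white noise potential on $\R^2$ and $\R^3$. \emph{Probab. Math. Phys.} 7 (2026).
\bibitem{Klo} F.~Klopp. Weak disorder localization and Lifshitz tails: continuous Hamiltonians. \emph{Ann. Henri Poincar\'e} 3 (2002).
\bibitem{Kup} A.~Kupiainen. Renormalization group and stochastic PDEs. \emph{Ann. Henri Poincar\'e} 17 (2016).
\bibitem{Lab} C.~Labb\'e. The continuous Anderson hamiltonian in $d\le3$. \emph{J. Funct. Anal.} 277 (2019).
\bibitem{Mat} T.~Matsuda. Integrated density of states of the Anderson Hamiltonian with two-dimensional white noise. arXiv:2011.09180.
\bibitem{Mey} N.~G.~Meyers. An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations. \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963).
\bibitem{NP} I.~Nourdin and G.~Peccati. \emph{Normal approximations with Malliavin calculus}. Cambridge University Press, 2012.
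\bibitem{NV} I.~Nourdin and F.~Viens. Density formula and concentration inequalities with Malliavin calculus. \emph{Electron. J. Probab.} 14 (2009).
\bibitem{PF} L.~Pastur and A.~Figotin. \emph{Spectra of random and almost-periodic operators}. Springer, 1992.
\bibitem{PSW} T.~Poerschke, G.~Stolz and J.~Weidmann. Expansions in generalized eigenfunctions of selfadjoint operators. \emph{Math. Z.} 202 (1989).
\bibitem{Sus} I.~M.~Suslov. Density of states near an Anderson transition in a four-dimensional space. Renormalizable models. \emph{Zh. Eksp. Teor. Fiz.} 111 (1997). arXiv:cond-mat/9912116.
\bibitem{Tal} G.~Talenti. Best constant in Sobolev inequality. \emph{Ann. Mat. Pura Appl.} 110 (1976).
\bibitem{Uek} N.~Ueki. Wegner estimates and localization for Gaussian random potentials. \emph{Publ. Res. Inst. Math. Sci.} 40 (2004).
\bibitem{Weg} F.~Wegner. Bounds on the density of states in disordered systems. \emph{Z. Phys. B} 44 (1981).
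\end{thebibliography}

\end{document}
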